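\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{prob}[lemma]{Problem}

\newcommand{\F}{\mathbb F}
\newcommand{\nz}{\mathbb N}
\newcommand{\rz}{\mathbb R}
\newcommand{\zz}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathcal N}
\newcommand{\T}{\mathcal T}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\tpsi}{\widetilde\psi}
\newcommand{\rad}{\mathrm{rad}}
\allowdisplaybreaks

\begin{document}
\title[Radial Fourier multipliers on free groups]{A characterization of radial
Fourier multipliers on the $L_p$ spaces of free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the radial Fourier multipliers on the noncommutative $L_p$
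spaces of a free group for $4\le p<\infty$ and $1<p\le\frac43$. Such a
multiplier is bounded if and only if it is completely bounded, if and only if
it is bounded on radial elements, if and only if its symbol satisfies an
explicit weighted condition. For every other $1<p<\infty$, $p\neq2$, testing
on radial elements is insufficient and no condition of this kind exists. The
proof interpolates between $L_4$ and the BMO space of the Poisson semigroup.
We deduce endpoint estimates for the wave group and for Bochner--Riesz means.
\end{abstract}

\maketitle
{\small {\bf Mathematics subject classification} (2020):
46L51 (43A22 42B15 47D06)}

\section*{Introduction}

Since Haagerup's paper \cite{Ha}, multipliers which depend only on the word
length have been a basic tool of Fourier analysis on free groups. Let $\F_r$ be
the free group on $2\le r\le\infty$ generators and let $N\la(g)=|g|\la(g)$ be
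the length operator on the group von Neumann algebra $VN(\F_r)$. A function
$\ph$ on $\nz=\{0,1,\dots\}$ defines the radial multiplier
$\ph(N)\la(g)=\ph(|g|)\la(g)$. Haagerup, Steenstrup and Szwarc \cite{HSS}
proved that $\ph(N)$ is completely bounded on $VN(\F_r)$ exactly when the Hankel
matrix $(\ph(i+j)-\ph(i+j+2))_{i,j\ge0}$ is of trace class. This article is
concerned with the $L_p$ form of their theorem.

\begin{prob}\label{pb}
Let $1<p<\infty$, $p\ne2$.
\begin{enumerate}
\item[(a)] Is there an explicit necessary and sufficient condition on $\ph$ for
$\ph(N)$ to be bounded on $L_p(VN(\F_r))$?
\item[(b)] Is it enough to test $\ph(N)$ on the commutative algebra of radial
elements?
\item[(c)] Is a bounded radial multiplier automatically completely bounded?
\end{enumerate}
\end{prob}

Parts (a) and (b) are the free counterpart of the radial multiplier problem on
$\rz^d$. There, Garrig\'os and Seeger \cite{GS} characterized the multipliers of
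radial $L_p$ functions for $1<p<\frac{2d}{d+1}$. Heo, Nazarov and Seeger
\cite{HNS} showed that the same condition gives boundedness on all of
$L_p(\rz^d)$ if $d\ge4$ and $p<\frac{2(d-1)}{d+1}$. The spectral measure of the
radial algebra of $\F_r$ behaves like that of $\rz^3$, so the analogy suggests a
positive answer for $p<\frac32$ and $p>3$.

On free groups, Bo\.zejko and Fendler \cite{BF} used radial elements to show
that partial sums diverge for $p<\frac32$ and $p>3$. Mei and de la Salle
\cite{MS} derived sufficient conditions from the trace class criterion, and
obtained the boundedness of Bochner--Riesz means of order $\delta>|1-\frac2p|$.
Estimates along geodesic paths are given in \cite{JMP} and \cite{MR}. Recently,
Gonz\'alez-P\'erez, Parcet, P\'erez Garc\'ia and Wang \cite{GPPW} studied radial
\emph{Schur} multipliers on Schatten classes and showed that Fourier--Schur
transference fails; see also Arhancet \cite{Ar}. Radial Fourier multipliers on
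mixed-norm substitutes for $L_p$ are treated in \cite{GLP}. On $L_p(VN(\F_r))$
itself, we know of no earlier necessary and sufficient condition for any $p$ in
Problem \ref{pb}.

Here is our condition. Fix $0\le\psi\in C_c^\infty(\frac12,2)$ with
$\sum_{j\in\zz}\psi(2^{-j}\xi)=1$ for $\xi>0$, and write
$\psi_j=\psi(2^{-j}\cdot)$. For $j\ge0$ put
\[
K_j^\ph(\theta)=\frac1{2\pi}\sum_{n}\ph(n)\psi_j(n)e^{-in\theta},\qquad
\om_j(\theta)=1+2^j|\sin\theta|,
\]
and, for $2\le p\le\infty$ and $\frac1p+\frac1{p'}=1$,
\[
[\ph]_p=|\ph(0)|+\sup_{j\ge0}\,2^{-\frac jp}
\big\|\om_j^{1-\frac2p}K_j^\ph\big\|_{L_{p'}(-\pi,\pi)} .
\]
For $r<\infty$ we denote by $L_p^\rad$ the subspace of radial elements. A radial
multiplier has the same norms for $p$ and $p'$, so we state the results for
$p>2$.

\begin{theorem}\label{main}
Let $2\le r\le\infty$ and $4\le p<\infty$. The following are equivalent.
\begin{enumerate}
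\item[(i)] $\ph(N)$ is completely bounded on $L_p(VN(\F_r))$.
\item[(ii)] $\ph(N)$ is bounded on $L_p(VN(\F_r))$.
\item[(iii)] $[\ph]_p<\infty$.
\item[(iv)] (For $r<\infty$.) $\ph(N)$ is bounded on $L_p^\rad$.
\end{enumerate}
The norms in (i) and (ii) are comparable to $[\ph]_p$, with constants
independent of $r$. Moreover, $\ph(N)$ is bounded from $L_\infty$ to the BMO
space of the semigroup $(e^{-tN})$ if and only if $[\ph]_\infty<\infty$.
\end{theorem}

The range of $p$ is the largest possible. In particular, the Euclidean analogy
predicts the wrong threshold.

\begin{theorem}\label{sharp}
Let $2\le r<\infty$ and $2<p<4$. There is a symbol $\ph$ such that $\ph(N)$ is
unbounded on $L_p(VN(\F_r))$, although
\begin{enumerate}
\item[(i)] $\ph(N)$ is bounded on $L_p^\rad$;
\item[(ii)] $|K_j^\ph|\le|K_j^{\ph_1}|+|K_j^{\ph_2}|$ for all $j$, where
$\ph_1(N)$ and $\ph_2(N)$ are completely bounded on $L_p(VN(\F_r))$.
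\end{enumerate}
\end{theorem}

This answers (b) for every $p$, and (a) and (c) for $p\notin(\frac43,4)$. In the
remaining interval we do not answer (a) or (c). There Theorem \ref{sharp} (ii)
shows that no condition on the size of the kernels $K_j^\ph$ can answer (a).

The idea behind Theorem \ref{main} comes from Junge and Mei \cite{JM}: a Markov
semigroup defines its own BMO space, and this space is an interpolation
endpoint. The space $L_\infty$ cannot play this role here, since the trace class
condition requires a sum over the dyadic scales where Theorem \ref{main} has a
supremum. The second endpoint is $p=4$, where an identity on the tree gives a
local smoothing inequality with no loss. The reduction of radial multipliers to
space-time estimates for the wave group is borrowed from the Euclidean theory
\cite{HNS}, and mean oscillation is used to add frequency scales in \cite{PRS}.
As applications we obtain a free version of the fixed time estimate of Miyachi
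\cite{Mi} and Peral \cite{Pe} (Corollary \ref{wave}), and the weak type of
Bochner--Riesz means at the critical index (Corollary \ref{BR}).

\section{Preliminaries and notation}

\subsection{Noncommutative $L_p$ spaces and radial multipliers}
Let $\N=\mathbb M_\kappa\otimes VN(\F_r)$ with its normalized trace $\tau$, and
let $L_p=L_p(\N)$. A multiplier is completely bounded on $L_p(VN(\F_r))$ if it
is bounded on $L_p(\N)$ uniformly in the matrix size $\kappa$. The constants in
$\lesssim$ and $\simeq$ depend only on $\psi$ and the exponents. In statements
about radial elements they may also depend on $r$. They never depend on
$\kappa$.

A \emph{polynomial} is a finite sum $x=\sum_g\hat x(g)\otimes\la(g)$, and
$\deg x$ is the largest length occurring in it. We write $|x|^2=x^*x$. We prove
our estimates for polynomials. Those involving $\|x\|_\infty$ extend to
$x\in\N$, since by Kaplansky's theorem $x$ is an $L_2$ limit of polynomials of
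norm at most $\|x\|_\infty$. We set
\[
T_t=e^{-tN},\qquad U_\theta=e^{i\theta N},\qquad P_d=1_{\{d\}}(N),\qquad
S_w=1_{[0,w]}(N).
\]
The wave group $U_\theta$ is unitary on $L_2$, and $U_\pi$ is a trace preserving
automorphism of $\N$. We have $(\ph(N)x)^*=\bar\ph(N)x^*$ and
$\tau((\ph(N)x)y)=\tau(x\,\ph(N)y)$. Hence $\ph(N)$ has the same norm on $L_p$
and $L_{p'}$, and likewise on $L_p^\rad$ and $L_{p'}^\rad$.

Two elementary inequalities will be used often. For $f\in C_c^\infty(-4,4)$,
$R\ge1$ and $|\theta|\le\pi$,
\begin{equation}\label{elem}
\Big|\sum_{n\in\zz}f(\tfrac nR)e^{-in\theta}\Big|\lesssim
\frac{R\,\|f\|_{C^3}}{(1+R|\theta|)^{3}},\qquad
\om_j(\sigma+\theta)\le\om_j(\sigma)(1+2^j|\theta|).
\end{equation}

\begin{lemma}\label{basic}
Let $t,R>0$ and $\theta\in\rz$.
\begin{enumerate}
\item[(i)] $\|U_\theta T_t\|_{\infty\to\infty}\le1+|\theta|/t$ and
$\|(U_\theta-1)T_t\|_{\infty\to\infty}\lesssim|\theta|/t$.
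\item[(ii)] If $f\in C_c^\infty(-4,4)$ and $1\le p\le\infty$, then
$\|f(N/R)U_\theta\|_{p\to p}\lesssim\|f\|_{C^3}(1+R|\sin\theta|)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \cite{HSS}, if $\ph(n)\to0$, the completely bounded norm of $\ph(N)$ on
$VN(\F_r)$ is at most the trace norm of $(\ph(i+j)-\ph(i+j+2))_{i,j\geq 0}$. For
$\ph(n)=e^{-zn}$, $\operatorname{Re}z>0$, this matrix has rank one, and we get
\[
\|e^{-zN}\|_{\infty\to\infty}\le\frac{|1-e^{-2z}|}{1-e^{-2\operatorname{Re}z}}
\le\frac{|z|}{\operatorname{Re}z}.
\]
This gives the first bound of (i), and the second for $|\theta|\ge t$. For
$|\theta|\le t$, Cauchy's estimate on discs of radius $t/2$ bounds the
derivative of $e^{-zN}$ by $C/t$ on the segment $[t,t-i\theta]$.

For (ii), composing with $U_\pi$ we may assume $|\theta|\le\frac\pi2$. Fourier
inversion gives $f(\xi)=\int g(s)e^{-\xi+is\xi}ds$ with
$|g(s)|\lesssim\|f\|_{C^3}(1+|s|)^{-3}$. Thus
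$f(N/R)U_\theta=\int g(s)U_{\theta+s/R}T_{1/R}\,ds$, and the case $p=\infty$
follows from (i). Duality and interpolation give the other cases.
\end{proof}

\subsection{The BMO space of the Poisson semigroup}
By \cite{Ha}, $\T=(T_t)$ is a semigroup of normal, unital, completely positive
and $\tau$-symmetric maps on $\N$. Following \cite{JM}, let
\[
\|x\|_{BMO^c}=\sup_{t>0}\big\|T_t|x-T_tx|^2\big\|_\infty^{\frac12},\qquad
\|x\|_{BMO}=\max\{\|x\|_{BMO^c},\|x^*\|_{BMO^c}\}.
\]
Let $L_p^0=\{x\in L_p:P_0x=0\}$, and let $BMO(\T)$ consist of the $x\in L_2^0$
with $\|x\|_{BMO}<\infty$. It is well known that $\T$ has a standard Markov
dilation (see \cite{Ri} and \cite[Section 5]{JM}). If $b$ is the cocycle with
$\|b(g)\|^2=|g|$ and $B_t$ is a cylindrical Brownian motion, one takes
$\pi_t(\la(g))=e^{i\sqrt2B_t(b(g))}\la(g)$ in $L_\infty(\Omega)\rtimes\F_r$ and
tensors with $\mathbb M_\kappa$. Hence \cite[Theorem 5.2 (i)]{JM} applies and
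reads as follows.

\begin{theorem}[Junge--Mei]\label{JM}
For $1\le p_0<p<\infty$ we have $[BMO(\T),L_{p_0}^0]_{p_0/p}=L_p^0$, with
equivalence constants depending only on $p$.
\end{theorem}

\subsection{Averages of the wave group}
Let $\tpsi_j=\psi_{j-1}+\psi_j+\psi_{j+1}$. This function equals $1$ on the
support of $\psi_j$ and is supported in $(2^{j-2},2^{j+2})$. For a finite
sequence $K=(K_j)_{0\le j\le J}$ of integrable $2\pi$-periodic functions, define
\[
M_Kx=\sum_j\int_{-\pi}^\pi K_j(\theta)\,U_\theta\tpsi_j(N)x\,d\theta,\qquad
\|K\|_{(p)}=\sup_j2^{-\frac jp}\big\|\om_j^{1-\frac2p}K_j\big\|_{p'} .
\]
Note that $P_0M_K=0$. If $K=(K_j^\ph)_{j\le J}$, then
$M_K=\sum_{j\le J}(\ph\psi_j)(N)$. So for a polynomial $x$ and large $J$,
\begin{equation}\label{repr}
\ph(N)x=\ph(0)P_0x+M_Kx .
\end{equation}

We record two reductions. First, $(M_Kx)^*=M_{\check K}x^*$ with
$\check K_j(\theta)=\overline{K_j(-\theta)}$, and
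$\|\check K\|_{(p)}=\|K\|_{(p)}$. Thus row estimates follow from column
estimates. Second, $\om_j$ is $\pi$-periodic. Cutting the circle in two halves,
we get $M_K=M_{K'}+M_{K''}U_\pi$, where $K',K''$ have norm at most $\|K\|_{(p)}$
and are supported in $|\theta|\le\frac\pi2$. When estimating $M_K$ we may
therefore assume
\begin{equation}\label{supp}
K_j(\theta)=0\quad\text{for }\tfrac\pi2<|\theta|\le\pi .
\end{equation}
For $|\theta|\le\frac\pi2$ we have $\om_j(\theta)\simeq1+2^j|\theta|$.

\section{Fourier multipliers from $L_\infty$ to BMO}

In this section we write $T_t|x|^2$ as the square of a column, on which
$U_\theta$ acts diagonally up to an error of size $|\theta|/t$. For $u\in\F_r$
let
\[
\partial_ux=\sum_{h:\,|uh|=|u|+|h|}\hat x(uh)\otimes\la(h).
\]
Put $\gamma_e(t)=1$ and $\gamma_u(t)=(1-e^{-2t})^{1/2}$ for $u\ne e$. Let $D_tx$
be the column with entries $\gamma_u(t)T_t\partial_ux$, $u\in\F_r$. The next
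lemma is a form of the usual factorization of $e^{-t|g^{-1}h|}$ along geodesics.

\begin{lemma}\label{column}
$|D_tx|^2=T_t|x|^2$. In particular $\|D_tx\|_\infty\le\|x\|_\infty$.
\end{lemma}

\begin{proof}
Let $a=e^{-t}$, and let $c$ be the length of the longest common prefix of $g$
and $g'$. In the expansion of $|D_tx|^2$, the term
$\hat x(g)^*\hat x(g')\otimes\la(g^{-1}g')$ occurs once for each common prefix.
Its total coefficient is
\[
a^{|g|+|g'|}\Big(1+(1-a^2)\sum_{l=1}^ca^{-2l}\Big)=a^{|g|+|g'|-2c}
=a^{|g^{-1}g'|}.\qedhere
\]
\end{proof}

For a bounded function $m$ on $\nz$, let $\Lambda_m$ multiply the $u$-th entry
of a column by $m(|u|)$. This map has norm at most $\|m\|_\infty$. We write
$\Lambda_\theta$ when $m(n)=e^{in\theta}$.

\begin{lemma}\label{diag}
$\|D_tU_\theta x-\Lambda_\theta D_tx\|_\infty\lesssim
\frac{|\theta|}t\|x\|_\infty$ for all $\theta\in\rz$ and $t>0$.
\end{lemma}

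\begin{proof}
Since $\partial_uU_\theta=e^{i\theta|u|}U_\theta\partial_u$, the $u$-th entry of
the difference is
\[
e^{i\theta|u|}\,\frac{\gamma_u(t)}{\gamma_u(t/2)}\;
(U_\theta-1)T_{t/2}\big[(D_{t/2}x)_u\big].
\]
The scalar factor has modulus at most $\sqrt2$. Lemma \ref{basic} (i) holds for
all $\kappa$, so it applies to columns. We conclude by Lemma \ref{column}.
\end{proof}

\begin{theorem}\label{bmo}
$\|M_Kx\|_{BMO}\lesssim\|K\|_{(\infty)}\|x\|_\infty$.
\end{theorem}

\begin{proof}
Assume \eqref{supp}, $\|\om_jK_j\|_1\le1$ for all $j$, and $\|x\|_\infty\le1$.
Write $M_K=\sum_jm_j(N)$ with
$m_j(n)=\tpsi_j(n)\int K_j(\theta)e^{in\theta}d\theta$. Fix $t>0$ and let
$y=x-T_tx$. By Lemma \ref{column}, we have to bound $\|D_tM_Ky\|_\infty$.

Suppose $2^jt\le1$. Then $\tpsi_j(N)(1-T_t)=f(2^{-j}N)$, where
$f(\xi)=\tpsi_0(\xi)(1-e^{-2^jt\xi})$ satisfies $\|f\|_{C^3}\lesssim2^jt$. By
Lemma \ref{basic} (ii),
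\[
\|D_tm_j(N)y\|_\infty\le\|m_j(N)y\|_\infty\lesssim2^jt\,\|\om_jK_j\|_1\le2^jt .
\]
These terms have a bounded sum.

Suppose $2^jt>1$. We have $m_j(n)=\int_\rz L_j(\theta)e^{in\theta}d\theta$,
where $L_j$ is the convolution of $K_j1_{[-\pi,\pi]}$ with $2^jh(2^j\cdot)$ for
a fixed Schwartz function $h$. Hence
\[
\int_\rz|\theta L_j(\theta)|d\theta\lesssim\|\theta K_j\|_1+2^{-j}\|K_j\|_1
\lesssim2^{-j}.
\]
Integrating Lemma \ref{diag} against $L_j$, we find
\[
\|D_tm_j(N)y-\Lambda_{m_j}D_ty\|_\infty\lesssim(2^jt)^{-1}.
\]
The $m_j$ are uniformly bounded and their supports have bounded overlap. So
$m=\sum_{2^jt>1}m_j$ is bounded by a constant, and
\[
\|D_tm(N)y\|_\infty\le\|\Lambda_mD_ty\|_\infty+C\sum_{2^jt>1}(2^jt)^{-1}
\lesssim1.\qedhere
\]
\end{proof}

We will need the following square function estimates. For a finite sequence let
\[
\|(y_j)\|_{rc}=\max\Big\{\Big\|\sum_j|y_j|^2\Big\|_2^{\frac12},\
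\Big\|\sum_j|y_j^*|^2\Big\|_2^{\frac12}\Big\}.
\]

\begin{cor}\label{LP}
We have $\|(\tpsi_j(N)x)_{j\ge0}\|_{rc}\lesssim\|x\|_4$. If each $y_j$ is
supported on lengths in $(2^{j-2},2^{j+2})$, then
$\|\sum_jy_j\|_4\lesssim\|(y_j)\|_{rc}$.
\end{cor}

\begin{proof}
Note that $\psi_j(N)=0$ for $j<0$. For signs $\eps_j$, a finite sum
$\sum_j\eps_j\psi_j(N)$ is contractive on $L_2$, and by \eqref{elem} it equals
$M_K$ with $\|K\|_{(\infty)}\lesssim1$. By Theorems \ref{bmo} and \ref{JM},
these sums are uniformly bounded on $L_4$. The noncommutative Khintchine
inequality \cite{LP} states that
$\mathbb E\|\sum\eps_jy_j\|_4\simeq\|(y_j)\|_{rc}$. This gives the first
assertion. The second follows in the same way from
\[
\sum_jy_j=\sum_{|a|\le2}\mathbb E\Big[\Big(\sum_i\eps_i\psi_{i+a}(N)\Big)
\Big(\sum_j\eps_jy_j\Big)\Big].\qedhere
\]
\end{proof}

\section{The wave group on $L_4$}

Left multiplication by $x$ on $L_2$ has norm $\|x\|_\infty$ and matrix
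$(\hat x(uv^{-1}))_{u,v\in\F_r}$. Let $(u|v)=\frac12(|u|+|v|-|uv^{-1}|)$ be the
length of the longest common suffix of $u$ and $v$. For $l\ge1$, let $E_l(x)$ be
the operator on $L_2$ with matrix $\hat x(uv^{-1})1_{(u|v)\ge l}$. It is the
block diagonal part of $x$ with respect to the sets of words having a given
suffix of length $l$. Therefore
\begin{equation}\label{El}
\|E_l(x)\|_{2\to2}\le\|x\|_\infty,\qquad
S_wE_l(x)=E_l(x)S_w=0\quad\text{if }l>w.
\end{equation}

\begin{lemma}\label{identity}
For polynomials $x,y$ we have
\[
U_\theta\big[(U_{-\theta}x)(U_\theta y)\big]
=xy+(1-e^{-2i\theta})\sum_{l\ge1}e^{2il\theta}E_l(x)y .
\]
\end{lemma}

\begin{proof}
On the left, the term $\hat x(uv^{-1})\hat y(v)\otimes\la(u)$ carries the factor
\[
e^{i\theta(|u|-|uv^{-1}|+|v|)}=e^{2i\theta(u|v)}
=1+(1-e^{-2i\theta})\sum_{l=1}^{(u|v)}e^{2il\theta}.\qedhere
\]
\end{proof}

The following local smoothing inequality improves when only the low frequencies
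of $|U_\theta x|^2$ are kept. This gain will allow us to add the dyadic scales.

\begin{prop}\label{smoothing}
For every $w\ge1$,
\[
\int_{-\pi}^\pi\big\|S_w|U_\theta x|^2\big\|_2^2\,
\frac{w\,d\theta}{(1+w|\sin\theta|)^2}\lesssim\|x\|_4^4 .
\]
\end{prop}

\begin{proof}
Let $d\nu=w(1+w|\sin\theta|)^{-2}d\theta$. This measure has bounded mass, and
$|1-e^{-2i\theta}|^2d\nu\le\frac4wd\theta$. Put
$B_\theta(x,y)=S_w[(U_{-\theta}x)(U_\theta y)]$. By Lemma \ref{identity},
\eqref{El} and Parseval's identity,
\[
\int\|B_\theta(x,y)\|_2^2\,d\nu\lesssim\|xy\|_2^2
+\frac1w\sum_{1\le l\le w}\|E_l(x)y\|_2^2\le2\|x\|_\infty^2\|y\|_2^2 .
\]
Since $B_\theta(x,y)^*=B_\theta(y^*,x^*)$, the integral is also
$\lesssim\|x\|_2^2\|y\|_\infty^2$. By bilinear complex interpolation
\cite[Theorem 4.4.1]{BL}, it is $\lesssim\|x\|_4^2\|y\|_4^2$. Finally,
$B_\theta(x^*,x)=S_w|U_\theta x|^2$.
\end{proof}

\begin{prop}\label{comm}
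Let $C_\theta(x,y)=(U_\theta x)y-U_\theta(xy)$. If $w\ge1$ and $\deg y\le w$,
then
\[
\int_{-\pi/2}^{\pi/2}\|C_\theta(x,y)\|_2^4\,\frac{d\theta}{\theta^2}
\lesssim w\,\|x\|_4^4\|y\|_4^4 .
\]
\end{prop}

\begin{proof}
Let $F(\theta)=U_{-\theta}[(U_\theta x)y]$, so that
$\|C_\theta(x,y)\|_2=\|F(\theta)-F(0)\|_2$. Lemma \ref{identity}, applied with
$-\theta$ and $U_\theta y$, gives
\[
F(\theta)-F(0)=x(U_\theta y-y)
+(1-e^{2i\theta})\sum_{1\le l\le w}e^{-2il\theta}E_l(x)U_\theta y .
\]
Hence $\|C_\theta(x,y)\|_2\le3w|\theta|\,\|x\|_\infty\|y\|_2$. On the other
hand, $F$ is an $L_2$-valued trigonometric polynomial of degree at most $w$, and
it is bounded by $\|x\|_2\|y\|_\infty$. Bernstein's inequality gives
$\|C_\theta(x,y)\|_2\le w|\theta|\,\|x\|_2\|y\|_\infty$.

Take $f\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$. By Lemma \ref{basic}
(ii), both bounds hold up to constants for
$(x,y)\mapsto C_\theta(x,f(N/w)y)$, with no restriction on $y$. By bilinear
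interpolation,
\[
\|C_\theta(x,y)\|_2\lesssim w|\theta|\,\|x\|_4\|y\|_4\qquad(\deg y\le w).
\]
This takes care of the integral over $|\theta|\le1/w$.

For $1/w<|\theta|\le\frac\pi2$ we estimate the two terms of $C_\theta$
separately. We have $\|U_\theta(xy)\|_2\le\|x\|_4\|y\|_4$ and
$\int_{1/w}^\infty\theta^{-2}d\theta=w$. Since $\deg(yy^*)\le2w$,
\[
\|(U_\theta x)y\|_2^2=\tau\big(S_{2w}(|U_\theta x|^2)\,yy^*\big)
\le\big\|S_{2w}|U_\theta x|^2\big\|_2\|y\|_4^2 .
\]
In this range $\theta^{-2}\le9w^2(1+2w|\sin\theta|)^{-2}$, and Proposition
\ref{smoothing} finishes the proof.
\end{proof}

\begin{theorem}\label{four}
$\|M_Kx\|_4\lesssim\|K\|_{(4)}\|x\|_4$.
\end{theorem}

\begin{proof}
Assume \eqref{supp} and $\|K\|_{(4)}\le1$, that is,
$\|\om_j^{1/2}K_j\|_{4/3}\le2^{j/4}$. Since
$\|\om_j^{-1/2}\|_4\lesssim2^{-j/4}$, we have
\[
\|K_j\|_1\lesssim1,\qquad\big\||\theta|^{\frac12}K_j\big\|_{4/3}
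\lesssim2^{-\frac j4}.
\]
Put $x_j=\tpsi_j(N)x$ and $y_j=\int K_j(\theta)U_\theta x_j\,d\theta$, and let
\[
X=\Big\|\sum_j|x_j|^2\Big\|_2,\qquad Y=\Big\|\sum_j|y_j|^2\Big\|_2 .
\]
We have
\[
y_jy_i^*=\int K_j(\theta)U_\theta(x_jy_i^*)\,d\theta
+\int K_j(\theta)C_\theta(x_j,y_i^*)\,d\theta .
\]
Since $\deg y_i^*\le2^{i+2}$, H\"older's inequality and Proposition \ref{comm}
give
\[
\|y_jy_i^*\|_2\lesssim\|x_jy_i^*\|_2+2^{\frac{i-j}4}\|x_j\|_4\|y_i\|_4 .
\]
Now $\|ab^*\|_2^2=\tau(|a|^2|b|^2)$ is symmetric in $a$ and $b$. Therefore
\begin{align*}
Y^2&\le2\sum_{i\le j}\|y_jy_i^*\|_2^2
\lesssim\sum_{i,j}\tau(|x_j|^2|y_i|^2)
+\sum_{i\le j}2^{\frac{i-j}2}\|x_j\|_4^2\|y_i\|_4^2\\
&\lesssim XY+\Big(\sum_j\|x_j\|_4^4\Big)^{\frac12}
\Big(\sum_i\|y_i\|_4^4\Big)^{\frac12}\le2XY .
\end{align*}
The last step holds because the two sums are the diagonal parts of $X^2$ and
$Y^2$, whose other terms are nonnegative. By Corollary \ref{LP},
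$Y\lesssim X\lesssim\|x\|_4^2$. The same argument applies to the $y_j^*$, so
$\|(y_j)\|_{rc}\lesssim\|x\|_4$. As $M_Kx=\sum y_j$, the second part of
Corollary \ref{LP} gives the assertion.
\end{proof}

\section{Interpolation}

\subsection{The necessary condition}
Let $r<\infty$, $q=2r-1$ and $W_n=q^{-n/2}\sum_{|g|=n}\la(g)$. Then
$W_1^2=W_2+1+\frac1q$ and $W_1W_n=W_{n+1}+W_{n-1}$ for $n\ge2$. By Kesten's
formula \cite{Ke}, the substitution $W_1=2\cos\theta$ identifies $L_p^\rad$ with
the $L_p$ space of the measure
\[
\frac{2(q+1)}{\pi q}\,\frac{\sin^2\theta\,d\theta}{|1-q^{-1}e^{2i\theta}|^2}
\simeq\sin^2\theta\,d\theta\quad\text{on }[0,\pi].
\]
The recurrence gives
\begin{equation}\label{Wn}
W_n=\frac{\sin(n+1)\theta-q^{-1}\sin(n-1)\theta}{\sin\theta},\qquad n\ge1 .
\end{equation}
It turns out that one test element per scale suffices, namely
$X_j=\sum_n\psi_j(n)W_n$. This is in the spirit of \cite{GS}; smooth radial sums
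are also used in \cite{Ar}.

\begin{prop}\label{nec}
For $2\le p\le\infty$ and $j\ge0$,
\[
\frac{\|\ph(N)X_j\|_{p'}}{\|X_j\|_{p'}}\simeq
2^{-\frac jp}\big\|\om_j^{1-\frac2p}K_j^\ph\big\|_{p'} .
\]
Consequently $[\ph]_p\lesssim\|\ph(N):L_p^\rad\to L_p^\rad\|$.
\end{prop}

\begin{proof}
For $j\le2$ both sides are comparable to $\max_n|\ph(n)\psi_j(n)|$. Let
$R=2^j\ge8$ and $a=1-\frac2p$, so that $ap'=2-p'$. Put
\[
g(\theta)=(e^{-i\theta}-q^{-1}e^{i\theta})K_j^\ph(\theta),\qquad
h(\theta)=g(\theta)-g(-\theta).
\]
By \eqref{Wn}, $\ph(N)X_j=\pi i\,h(\theta)/\sin\theta$. Hence
$\|\ph(N)X_j\|_{p'}\simeq\||\sin\theta|^ah\|_{p'}$.

We claim that $\|(R|\sin\theta|)^ah\|_{p'}\simeq\|\om_j^ah\|_{p'}$. One
inequality is trivial. As $h$ has degree at most $3R$, Nikolskii's inequality
gives $\|h\|_\infty\lesssim R^{1/p'}\|h\|_{p'}$. The set
$\{R|\sin\theta|<c\}$, $c\le 1$, has measure $\lesssim c/R$, so it contributes
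$\lesssim c^{1/p'}\|h\|_{p'}$ to $\|\om_j^ah\|_{p'}$. For small $c$ this can be
absorbed. On the complement $\om_j\lesssim R|\sin\theta|$, and the claim
follows.

Next, $g$ has frequencies in $[-3R,-3R/8]$, while $g(-\theta)$ has positive
frequencies. So $g$ is obtained from $h$ by a smooth frequency cutoff at scale
$R$, and \eqref{elem} gives $\|\om_j^ag\|_{p'}\lesssim\|\om_j^ah\|_{p'}$. The
converse holds since $\om_j$ is even. As $|g|\simeq|K_j^\ph|$, we have shown
that
\[
\|\ph(N)X_j\|_{p'}\simeq R^{-a}\|\om_j^aK_j^\ph\|_{p'} .
\]
For $\ph=1$ the right side is $\simeq R^{-a}R^{1/p}$, by \eqref{elem} and
because $|K_j^1(\theta)|\gtrsim R$ for $|\theta|\le\frac1{4R}$. We divide the
two estimates. The last assertion follows by duality.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Clearly (i) implies (ii), and (ii) implies (iv). By Proposition \ref{nec}, (iv)
implies (iii). Applying that proposition to $\F_2\subset\F_r$, we see that (ii)
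implies (iii) for all $r\le\infty$, with a constant independent of $r$.

Assume $[\ph]_p\le1$. By \eqref{repr} it suffices to bound $M_K$ on $L_p$ for
$K=(K_j^\ph)_{j\le J}$, uniformly in $J$ and $\kappa$. For $p=4$ this is Theorem
\ref{four}. Let $p>4$. The functions $a_j=2^{-j/p}\om_j^{1-2/p}K_j$ are bounded,
and $\|a_j\|_{p'}\le1$. Let $x=u|x|\in\N$ with $\|x\|_p=1$. By density we may
assume that $|x|$ has finite spectrum. For $0\le\operatorname{Re}z\le1$ define
\[
K_j^z=2^{\frac{jz}4}\,\om_j^{\frac z2-1}\operatorname{sgn}(a_j)\,
|a_j|^{p'(1-\frac z4)},\qquad x^z=u|x|^{\frac{pz}4},\qquad F(z)=M_{K^z}x^z .
\]
Since $J$ is finite, Lemma \ref{basic} (ii) shows that $F$ is bounded and
continuous on the strip and analytic inside, with values in $L_\infty^0$.

On $\operatorname{Re}z=0$ we have $\|K^z\|_{(\infty)}\le1$ and
$\|x^z\|_\infty\le1$, so $\|F(z)\|_{BMO}\lesssim1$ by Theorem \ref{bmo}. On
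$\operatorname{Re}z=1$ we have $\|K^z\|_{(4)}\le1$ and $\|x^z\|_4=1$, so
$\|F(z)\|_4\lesssim1$ by Theorem \ref{four}. Finally $F(4/p)=M_Kx$. Theorem
\ref{JM} with $p_0=4$ gives $\|M_Kx\|_p\lesssim1$. This proves (i).

It remains to treat the endpoint. If $[\ph]_\infty<\infty$, Theorem \ref{bmo}
and \eqref{repr} give $\|\ph(N)x\|_{BMO}\lesssim[\ph]_\infty\|x\|_\infty$.
Conversely, suppose $\|\ph(N)x\|_{BMO}\le\|x\|_\infty$ for all $x$. The
Kadison--Schwarz inequality gives $\|T_t(1-T_t)y\|_\infty\le\|y\|_{BMO}$. Take
$t=2^{-j}$ and apply Lemma \ref{basic} (ii) to
$f(\xi)=\tpsi_0(\xi)e^\xi(1-e^{-\xi})^{-1}$. We obtain
$\|(\ph\tpsi_j)(N)\|_{\infty\to\infty}\lesssim1$. Proposition \ref{nec} for the
symbol $\ph\tpsi_j$ now gives $\|\om_jK_j^\ph\|_1\lesssim1$. \qed

\subsection{Applications}
The first application holds for all $1<p<\infty$.

\begin{cor}\label{wave}
Let $1<p<\infty$ and $\alpha=|1-\frac2p|$. Then
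$(1+|\sin\theta|N)^{-\alpha}e^{i\theta N}$ is completely bounded on
$L_p(VN(\F_r))$, uniformly in $\theta$. If $\theta\notin\pi\zz$ and
$0\le\alpha<|1-\frac2p|$, it is unbounded.
\end{cor}

\begin{proof}
We may assume $p>2$. Let $\ph_z(n)=e^{in\theta}(1+n|\sin\theta|)^{-z}$. For
$\operatorname{Re}z=1$ and $|\sigma|\le\pi$, \eqref{elem} gives
\[
|K_j^{\ph_z}(\theta+\sigma)|\lesssim(1+|z|)^3\,\om_j(\theta)^{-1}\,
2^j(1+2^j|\sigma|)^{-3},
\]
and then $[\ph_z]_\infty\lesssim(1+|z|)^3$. For $\operatorname{Re}z=0$ we have
$|\ph_z|=1$. We interpolate the family
$e^{z^2}\sum_{j\le J}(\ph_z\psi_j)(N)$ as above, using Theorem \ref{bmo} and
Theorem \ref{JM} with $p_0=2$. This gives the first assertion. For real $\alpha$
and $|\sigma|\le2^{-j-2}$ we have
$|K_j^{\ph_\alpha}(\theta+\sigma)|\gtrsim2^j\om_j(\theta)^{-\alpha}$. So
$[\ph_\alpha]_p\gtrsim\sup_j\om_j(\theta)^{1-2/p-\alpha}$, and Proposition
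\ref{nec} gives the second assertion.
\end{proof}

Let $B_R^\delta=(1-N^2/R^2)_+^\delta$, $R\ge1$, $\delta>0$, be the
Bochner--Riesz means. Part (ii) below is a free analogue of Christ's endpoint
estimate \cite{Ch}, and we derive it as in \cite{HNS}.

\begin{cor}\label{BR}
Let $1<p\le\frac43$ and $\delta_p=\frac3p-2$.
\begin{enumerate}
\item[(i)] $\sup_R\|B_R^\delta\|_{p\to p}<\infty$ if and only if
$\delta>\delta_p$.
\item[(ii)] If $p<\frac43$, then
$\|B_R^{\delta_p}x\|_{p,\infty}\lesssim\|x\|_p$ uniformly in $R$.
\end{enumerate}
\end{cor}

\begin{proof}
Let $\ph$ be the symbol of $B_R^\delta$. The Fourier transform of
$\psi(\xi)(1-a^2\xi^2)_+^\delta$ is $O((1+|s|)^{-1-\delta})$ uniformly in $a>0$.
By Poisson summation,
\begin{equation}\label{BRker}
|K_j^\ph(\theta)|\lesssim2^j(1+2^j|\theta|)^{-1-\delta},\qquad|\theta|\le\pi .
\end{equation}
Hence $[\ph]_{p'}^p\lesssim\int_\rz(1+|s|)^{2-p(2+\delta)}ds$, which is finite
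exactly when $\delta>\delta_p$. For $a=1$ the transform has modulus
$\simeq|s|^{-1-\delta}$ at infinity, because $\psi(1)=1$. If $R=2^j\to\infty$,
then $2\pi R^{-1}K_j^\ph(s/R)$ converges pointwise to this transform. By Fatou's
lemma, $[\ph]_{p'}\to\infty$ when $\delta\le\delta_p$. Theorem \ref{main} gives
(i).

For (ii), at most three nonzero pieces $(\ph\psi_j)(N)$ have $2^j\ge R/4$. The
rest of $B_R^{\delta_p}$ is uniformly bounded on $L_p$ by Lemma \ref{basic}
(ii). Fix such a $j$, let $d\nu=2^j\om_j^2d\theta$, and put
$(Lx)(\theta)=\om_j(\theta)^{-1}U_\theta\tpsi_j(N)x$. Then $L$ maps $L_s$ to
$L_s(\nu\otimes\tau)$ with bounded norm for $s=\infty$, by Lemma \ref{basic}
(ii), and for $s=4$, by Proposition \ref{smoothing} with $w=2^{j+3}$. The
transpose $L^t$ is therefore bounded on $L_1$ and $L_{4/3}$, and by real
interpolation on $L_{p,\infty}$.

Now $(\ph\psi_j)(N)x=L^t(b\otimes x)$ with $b=2^{-j}\om_j^{-1}K_j^\ph$. By
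\eqref{BRker}, $|b|\lesssim\om_j^{-3/p}$. Since $\nu\{\om_j\le s\}\lesssim s^3$,
we get
$\|b\otimes x\|_{p,\infty}\le\|b\|_{L_{p,\infty}(\nu)}\|x\|_p\lesssim\|x\|_p$.
\end{proof}

\section{Optimality of the range}

In this section $\kappa=1$. Theorem \ref{sharp} rests on a non-radial example,
which plays the role of Knapp's example in Euclidean analysis.

\begin{prop}\label{knapp}
For $2<p<\infty$ and $d\ge16$, the norm of $P_d$ on $L_p(VN(\F_2))$ is
$\gtrsim d^{\frac12-\frac1p}$.
\end{prop}

Let $\chi:\F_2\to\zz$ be the homomorphism with values $1$ and $2$ on the two
generators. It takes distinct values on the four letters. Let $0<\eta\le1$ and
$\eps=\sqrt{\eta/d}$. The constants in the next two lemmas do not depend on
$\eta$ or $d$. For reduced words put
\[
\Phi(s_1\cdots s_n)=\sum_mm\chi(s_m),\qquad
\Psi(s_1\cdots s_{2k})=\sum_m\min(m,2k+1-m)\chi(s_m),
\]
and
\[
V_n=3^{-\frac n2}\sum_{|g|=n}e^{i\eps\Phi(g)}\la(g),\qquad
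\rho_k=3^{-k}\sum_{|h|=2k}e^{i\eps\Psi(h)}\la(h).
\]
The $\rho_k$ are selfadjoint and mutually orthogonal, $\rho_0=1$, and
$\|\rho_k\|_2^2=\frac43$ for $k\ge1$.

Two words of length $n$ can be written uniquely as reduced products $gu$ and
$g'u$, where $|g|=|g'|=k$ and $h=gg'^{-1}$ is reduced. Then
$\Phi(gu)-\Phi(g'u)=\Psi(h)$. For a given $h$ with $0<k<n$ there are
$2\cdot3^{n-k-1}$ choices of $u$. Hence
\begin{equation}\label{Yn}
Y_n:=V_nV_n^*=\frac43+\frac23\sum_{k=1}^{n-1}\rho_k+\rho_n,\qquad n\ge1 .
\end{equation}
Since $Y_n\ge0$, it follows that
\begin{equation}\label{moments}
\|Y_n\|_1=\frac43,\qquad\tau(Y_n^2)\ge\frac n2,\qquad
\Big\|\sum_{k=1}^n\rho_k\Big\|_1\lesssim1 .
\end{equation}

\begin{lemma}\label{third}
$\tau(Y_d^3)\lesssim d^2\eta^{-\frac12}$.
\end{lemma}

\begin{proof}
The number $|\tau(\rho_i\rho_j\rho_k)|$ is symmetric in $i,j,k$. By \eqref{Yn}
it suffices to sum it over $0\le i\le j\le k\le d$. Put $t=k-j$ and $l=j-i$.
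Three words of lengths $2i,2j,2k$ with product $e$ have a unique reduced form
$uv^{-1}$, $vw^{-1}$, $wu^{-1}$. The lengths of $u,v,w$ are determined by
$i,j,k$; their sum is $i+j+k$ and $|w|=k+l$. So there are $O(3^{i+j+k})$ such
triples.

Fix $u$ and $v$. The phase depends on $w=w_1\cdots w_{k+l}$ through
$\sum_m\theta_m\chi(w_m)$, where
\[
\theta_m=\eps\big(\min(m,2k+1-m)-\min(m,2j+1-m)\big)=
\begin{cases}0,&m\le j,\\ (2(m-j)-1)\eps,&j<m\le k,\\ 2t\eps,&k<m\le k+l.
\end{cases}
\]
Choose $w$ uniformly among the admissible words and condition on its letters of
even index. The letters of odd index are then independent. Each of them, except
possibly the last letter of $w$, is uniform on a set of at least two letters.
For such a letter and $|\theta|\le\frac\pi4$ we have
$|\mathbb E\,e^{i\theta\chi(w_m)}|\le e^{-c\theta^2}$. We repeat this with even
and odd exchanged and take the geometric mean. With a new $c>0$, this gives
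\[
|\tau(\rho_i\rho_j\rho_k)|\lesssim
\exp\Big(-c\sum_{m:\,\theta_m\le\pi/4}\theta_m^2\Big).
\]
If $2t\eps\le\frac\pi4$, the right side is $\lesssim e^{-c(l+1)t^2\eps^2}$.
Otherwise the indices $j<m\le j+\frac\pi{8\eps}$ contribute
$\gtrsim1/\eps\ge\sqrt d$ to the sum. Summing over $t$, then $l$, then $i$, we
obtain
\[
\tau(Y_d^3)\lesssim d\sum_{l=0}^d\Big(1+\frac1{\eps\sqrt{l+1}}\Big)
+d^3e^{-c'\sqrt d}\lesssim d^2\eta^{-\frac12}.\qedhere
\]
\end{proof}

\begin{lemma}\label{flat}
Let $x=V_d-V_{d-2}$. Then $xx^*=A+B$ with $\|A\|_2\lesssim1$ and
$\|B\|_1\lesssim\eta$.
\end{lemma}

\begin{proof}
For $l\ge1$ and a letter $s$, let $\mu_l(s)$ be the mean of $e^{2i\eps\chi(u)}$
over the reduced words $u$ of length $l$ beginning with $s$. Put $\mu_0(s)=1$.
Let $\mu_l$ be the average of $\mu_l(s)$ over the four letters. It is real, as
one sees by inverting both generators. With $e_l(s)=\mu_l(s)-\mu_l$ we have
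\[
\mu_{l+1}(s)=e^{2i\eps\chi(s)}\Big(\mu_l-\frac13e_l(s^{-1})\Big),
\]
and the bracket has modulus at most $1$. Thus
$e_{l+1}(s)=-\frac13e_l(s^{-1})+O(\eps)$, which gives $e_l(s)=O(\eps)$ uniformly
in $l$. Both $\chi(s)$ and $e_l(s)$ have average zero. Averaging the recursion
therefore yields $\mu_{l+1}-\mu_l=O(\eps^2)$.

We now expand $V_dV_{d-2}^*$. A word $h=h_1\cdots h_{2k}$, $1\le k\le d-1$,
arises from the pairs $gu$, $g'u$ with $h=gg'^{-1}$, $|g|=k+1$, $|g'|=k-1$ and
$|u|=d-1-k$. For these,
\[
\Phi(gu)-\Phi(g'u)=\Psi(h)+\chi(h_{k+1})+2\chi(u).
\]
If $1<k<d-1$, there are two admissible first letters for $u$. So the coefficient
of $\la(h)$ is
\[
3^{-k}e^{i\eps\Psi(h)}\Big(\frac23\mu_{d-1-k}+O(\eps)\Big).
\]
For $k=1$ and $k=d-1$ it is $O(3^{-k})$. Hence $V_dV_{d-2}^*$ differs from
$\frac23\sum_{k=1}^{d-1}\mu_{d-1-k}\rho_k$ by an element whose squared $L_2$
norm is $\lesssim1+d\eps^2\le2$. Together with \eqref{Yn}, this gives
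$xx^*=A+B$ with $\|A\|_2\lesssim1$ and
\[
B=\frac43\sum_{k=1}^{d-1}(1-\mu_{d-1-k})\rho_k .
\]
The coefficients vanish at $k=d-1$ and have total variation
$O(d\eps^2)=O(\eta)$. Summation by parts and \eqref{moments} give
$\|B\|_1\lesssim\eta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{knapp}]
Let $f=1_{(3d/16,\infty)}(Y_d)$. By \eqref{moments}, $\tau(f)\le8/d$ and
$\tau(Y_d^2(1-f))\le d/4$. Therefore
\[
\frac d4\le\tau(Y_d^2f)\le\tau(Y_df)^{\frac12}\tau(Y_d^3)^{\frac12}.
\]
By Lemma \ref{third}, $\|fV_d\|_2^2=\tau(Y_df)\gtrsim\eta^{1/2}$.

Let $x$ be as in Lemma \ref{flat} and $f'=1_{(\eta^{-2},\infty)}(xx^*)$. Then
$\tau(f')\le\eta^2\|x\|_2^2\le3\eta^2$, and
\[
\|f'x\|_2^2\le\|A\|_2\,\tau(f')^{\frac12}+\|B\|_1\lesssim\eta .
\]
The element $y=(1-f')x$ satisfies $\|y\|_\infty\le1/\eta$. Since $P_dx=V_d$,
\[
\|fP_dy\|_2\ge\|fV_d\|_2-\|f'x\|_2\ge c\eta^{\frac14}-C\eta^{\frac12}.
\]
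Fix $\eta$, independently of $d$, so that the right side is positive. By
H\"older's inequality, $\|fP_dy\|_2\le(8/d)^{\frac12-\frac1p}\|P_dy\|_p$. As
$\|y\|_p\le1/\eta$, the assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
Since $2<p<4$, we can choose $\beta$ with
$\max\{0,1-\frac3p\}<\beta<\frac12-\frac1p$. Choose an integer $j_0\ge4$ such
that $\psi\ge\frac12$ on $[1,1+2^{-j_0}]$. Let $I$ be the set of multiples of
$4$ which are at least $j_0$, and define
\[
\ph(N)=\sum_{j\in I}2^{-\beta j}P_{2^j}.
\]
For $j\in I$ we have $\psi_j(N)\ph(N)=2^{-\beta j}P_{2^j}$. By Lemma \ref{basic}
(ii) and Proposition \ref{knapp}, $\ph(N)$ is unbounded on $L_p(VN(\F_2))$,
hence on $L_p(VN(\F_r))$.

On $L_p^\rad$ the projection $P_d$ has rank one and norm
$\|W_d\|_p\|W_d\|_{p'}\|W_d\|_2^{-2}\le\|W_d\|_p$. By \eqref{Wn},
$|W_d|\lesssim\min(d,1/\sin\theta)$, so
$\|W_d\|_p^p\lesssim(1+d^{p-3})\log d$. The series defining $\ph(N)$ thus
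converges absolutely on $L_p^\rad$. This is (i).

For $j\in I$ let $L=2^{j-j_0}$. The Rudin--Shapiro polynomials
$Q_i(\zeta)=\sum_{m<L}a_{i,m}\zeta^m$, $i=1,2$, have coefficients $\pm1$ and
satisfy $|Q_1|^2+|Q_2|^2=2L$ on the unit circle. Put
\[
\ph_{i,j}(2^j+m)=\frac{a_{i,m}}{\sqrt L\,\psi_j(2^j+m)},\qquad0\le m<L,
\]
and $\ph_{i,j}=0$ elsewhere. Then $\|\ph_{i,j}\|_\infty\lesssim2^{-j/2}$. Also
$\|\ph_{i,j}\|_{\ell_2}\le2$, so $[\ph_{i,j}]_4\lesssim2^{j/4}$ by Parseval's
identity. By Theorem \ref{main} and interpolation between $L_2$ and $L_4$, the
completely bounded norm of $\ph_{i,j}(N)$ on $L_p$ is $\lesssim2^{j(1-3/p)}$.
Hence $\ph_i=\sum_{j\in I}2^{-\beta j}\ph_{i,j}$ defines a completely bounded
multiplier. For $j\in I$,
\[
|K_j^{\ph_1}|+|K_j^{\ph_2}|=\frac{2^{-\beta j}}{2\pi\sqrt L}
\big(|Q_1(e^{-i\theta})|+|Q_2(e^{-i\theta})|\big)
\ge\frac{2^{-\beta j}}{2\pi}=|K_j^\ph|,
\]
and $K_j^\ph=0$ for $j\notin I$. This is (ii).
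\end{proof}

{\bf Open problems.} The results above leave the following questions.

\medskip
(i) {\it The interval $\frac43<p<4$.} Describe the radial multipliers in this
range, and decide whether they are automatically completely bounded. By Theorem
\ref{sharp} (ii), a description has to take the oscillation of the kernels
$K_j^\ph$ into account.

\medskip
(ii) {\it Weak type endpoints.} Does Corollary \ref{BR} (ii) hold for $p=1$ or
for $p=\frac43$?

\medskip
(iii) {\it Hyperbolic groups.} A version of the trace class condition is
sufficient on every hyperbolic group \cite{MS}. Is there a corresponding form of
Theorem \ref{main}? There $e^{-tN}$ need not be positive, so Theorem \ref{JM}
does not apply.

\end{document}
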